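# Lengths of closed geodesics and of geodesics between two points

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M^n$ be a closed Riemannian manifold of diameter $d$. It has long been asked whether $M^n$ carries a closed geodesic of length at most $C(n)d$. We prove that it does if its Ricci curvature is nonnegative. More generally, any lower bound for $d^2\,\mathrm{Ric}$ gives such an estimate, with no assumption on the volume. Our second result needs no curvature assumption. Suppose that $M$ is simply connected and that the sum of the first $m$ Betti numbers of its loop space grows at least like $m^r$. Then any two non-conjugate points are joined by $k$ geodesics of length at most $Ck^{1/r+\varepsilon}d$, where $C$ does not depend on the metric. The exponent $1/r$ is optimal. Both results follow from one compactness theorem for homotopies through short paths.

## 1. Introduction

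By a theorem of L. Lyusternik and A. Fet, every closed Riemannian manifold carries a non-trivial closed geodesic. By a theorem of J.-P. Serre, any two of its points are joined by infinitely many geodesics. Both proofs pull tight a topologically non-trivial family of curves, and neither says how long the curves of the family must be. Throughout the paper, manifolds are connected and $d$ denotes the diameter. The following companion of M. Gromov's question about the volume is a basic problem of the subject (see [R], [WZ]).

**Question 1.** Does every closed Riemannian manifold $M^n$ carry a non-trivial closed geodesic of length at most $C(n)d$?

If $M$ is not simply connected, the bound $2d$ is elementary. The two-sphere was settled by C. Croke [Cr]. In higher dimensions, the known estimates for simply connected manifolds use either a positivity assumption or a lower bound for the volume:

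- R. Rotman [R] obtained the bound $8\pi(n-1)$ when $\mathrm{Ric}\ge n-1$.
- A. Nabutovsky and R. Rotman [NR1] obtained a bound in terms of the diameter and of lower bounds for the sectional curvature and the volume. See also [BCRS].
- N. Wu and Z. Zhu [WZ] treated four-manifolds with $|\mathrm{Ric}|\le3$, bounded diameter and volume bounded below.

To our knowledge, Question 1 was open even for nonnegative sectional curvature. Our first result is the following.

**Theorem 2.** For all $n\ge2$ and $\kappa\ge0$ there is a constant $C=C(n,\kappa)$ with the following property. Let $M^n$ be a closed Riemannian manifold with $\mathrm{Ric}\ge-\kappa/d^2$. Then:

(a) $M$ carries a non-trivial closed geodesic of length at most $Cd$.

If $M$ is simply connected, then moreover:

(b) Every loop of length $l$ can be contracted, with its base point fixed, through loops of length at most $l+Cd$.

(c) Every $m$-dimensional family of paths between two points is homotopic to a family of paths of length at most $(m+1)Cd$.

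Taking $\kappa=0$ answers Question 1 for manifolds of nonnegative Ricci curvature. Part (c) makes the constant in Gromov's theorem on loop spaces [G1] uniform. Without a curvature assumption, (b) fails already on $S^2$, by the construction of S. Frankel and M. Katz [FK].

We now turn to geodesics between two points. Nabutovsky and Rotman [NR2] conjectured that there are always $k$ of them of length at most $kd$. This fails for some Zoll spheres [BCK]. Linear bounds hold on surfaces (see [Ch]), and the bound $4nk^2d$ holds in all dimensions [NR3]. For a fixed metric and non-conjugate points, Morse theory usually gives far more geodesics than these estimates do. Our second result recovers this count, in the polynomial range, with no information about the metric except its diameter. Let $b_j(\Omega M)$ denote the Betti numbers of the based loop space over any fixed field.

**Theorem 3.** For all $p>0$ and $0<\varepsilon<1$ there is $L_0=L_0(p,\varepsilon)$ with the following property. Let $x,y$ be non-conjugate points of a closed simply connected Riemannian manifold $M$ of any dimension, and let $L\ge L_0$. Then the number of geodesics from $x$ to $y$ of length at most $Ld$ is at least
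$$\min\Big\{L^p,\ \sum_{j\le L^{1-\varepsilon}}b_j(\Omega M)\Big\}.$$

Taking $p=r$, we obtain:

**Corollary 4.** Let $M$ be closed and simply connected. Suppose that $\sum_{j\le m}b_j(\Omega M)\ge cm^r$ for all $m$, where $c,r>0$. Then for every metric on $M$, every $\varepsilon>0$ and every $k$, any two non-conjugate points are joined by $k$ geodesics of length at most
$$C(c,r,\varepsilon)\,k^{1/r+\varepsilon}\,d.$$

A product of $r$ round spheres shows that $1/r$ cannot be lowered. If the algebra $H^*(M;\mathbb Q)$ needs at least two generators, then $H^*(\Omega M;\mathbb Q)$ contains a polynomial algebra in two variables [VS], and one can take $r=2$. On such manifolds the conjectured bound $kd$ therefore holds for non-conjugate points and all $k\ge k_0$, where $k_0$ does not depend on the metric. If $M$ is rationally hyperbolic, every $r$ is allowed [FHT], and the bound becomes $Ck^\varepsilon d$.

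**Remark.** Our constants come from a compactness argument and are not explicit. We do not settle Question 1 without a curvature assumption.

The idea is to identify two loops only if they are homotopic through loops of bounded length. Along a sequence of simply connected manifolds this produces a group, which need not be trivial. We show that if this group is modelled on a Lie group, then that Lie group is compact.

For this we adapt the arguments of E. Breuillard, B. Green and T. Tao [BGT], which build on work of A. Gleason and E. Hrushovski [H]. Their theorem cannot be quoted directly, because no single length bound decides equality in our group. The closest earlier result for genuine covering spaces is the diameter ratio theorem of V. Kapovitch and B. Wilking [KW].

## 2. Short homotopies

Paths are piecewise smooth. We write $|\alpha|$ for the length, $\alpha\beta$ for the concatenation, and $\alpha^{-1}$ for the reversed path. We write $\alpha\sim_T\beta$ if $\alpha$ and $\beta$ are homotopic, with fixed endpoints, through paths of length at most $T$.

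Attaching a path $\sigma$ to one end of a homotopy raises $T$ by $|\sigma|$, and a subpath $\sigma\sigma^{-1}$ can be retracted without increasing length. For example, $\alpha\sigma\sim_T\beta$ implies $\alpha\sim_{T+|\sigma|}\beta\sigma^{-1}$. Every path can be deformed into a fine inscribed broken geodesic without increasing its length. Hence, by compactness, the loops at $x$ of length at most $R$ fall into finitely many classes under $\sim_{R+1}$.

**Definition 5.** Let $S(M,x)$ be the infimum of the numbers $S$ with the following property: for some $0<a<b$, every path of length at most $b$ starting at $x$ is $\sim_S$ to a path of length at most $a$.

The next lemma is a version of the main construction of [NR3]. We include a short proof.

**Lemma 6.** Let $S>S(M,x)$. Let $\gamma_z$ be a continuous family of paths from $x$ to $y$, parametrized by a finite simplicial complex of dimension $m$. Then this family is homotopic to a family of paths of length at most $2(m+1)S$. During the homotopy, the path with parameter $z$ has length at most $|\gamma_z|+2(m+1)S$.

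**Proof.** Choose $S'<S$ and $a<b$ as in Definition 5. Cover the complex by open sets $U_1,\dots,U_J$ with multiplicity at most $m+1$, and choose $z_j\in U_j$. Take the sets so small that, for $z\in U_j$, the distance from $\gamma_z(t)$ to $\gamma_{z_j}(t)$ is less than both $S-S'$ and the injectivity radius. Divide $[0,1]$ into intervals on which every $\gamma_{z_j}$ has length at most $b-a$. Reparametrize all the paths so that they pause at each division point.

There is a continuous family of paths of length at most $S'$ from $x$ to $\gamma_{z_j}(t)$. Indeed, start with the constant path, extend it along $\gamma_{z_j}$ while $\gamma_{z_j}$ moves, and shorten it to length at most $a$ during each pause. Appending the short geodesic to $\gamma_z(t)$ gives paths $\alpha^j_{z,t}$ from $x$ to $\gamma_z(t)$. They have length at most $S$ and depend continuously on $(z,t)\in U_j\times[0,1]$.

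Let $\phi_j$ be a partition of unity subordinate to the cover, and put $s_j=\phi_1(z)+\dots+\phi_j(z)$. Choose functions $0\le\chi_j\le1$ supported in $U_j$ and equal to $1$ on the support of $\phi_j$. In front of the piece $\gamma_z|_{[s_{j-1},s_j]}$ grow a spike, which runs backwards along the fraction $\chi_j(z)$ of $\alpha^j_{z,s_{j-1}}$ and then returns. On the support of $\phi_j$, the spike and the piece together form the path
$$(\alpha^j_{z,s_{j-1}})^{-1}\,\alpha^j_{z,t}\,\gamma_z|_{[t,s_j]}$$
with $t=s_{j-1}$. Now let $t$ increase to $s_j$. Nothing moves where $\phi_j=0$, so this is a continuous homotopy. The result is a product of $J$ paths of length at most $2S$, of which at most $m+1$ are non-constant. QED.

It remains to estimate $S(M,x)$. Fix a non-principal ultrafilter on $\mathbb N$. Limits over $i$, and the words "almost all $i$", refer to it. Let $(M_i,x_i)$ be closed simply connected Riemannian manifolds of diameter at most $1$, and let $\Lambda_i\ge0$ be arbitrary numbers. For paths in $M_i$, write $\alpha\approx_T\beta$ if $\alpha\sim_{\Lambda_i+T}\beta$.

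**Definition 7.** The sequence $(M_i,x_i,\Lambda_i)$ is *precompact* if for all $R,\delta>0$ there are $K,T$ such that the following holds for almost all $i$. There are $K$ paths $\beta_j$ from $x_i$, of length at most $T$, such that every path $\alpha$ from $x_i$ with $|\alpha|\le R$ satisfies $\alpha\approx_T\beta_j\sigma$ for some $j$ and some path $\sigma$ with $|\sigma|\le\delta$.

Consider sequences $\alpha=(\alpha_i)$ of paths in $M_i$ of bounded length. Call two of them *equivalent* if there is $T$ such that $\alpha_i\approx_T\beta_i$ for almost all $i$. Let $\|\alpha\|$ be the infimum of $\lim|\beta_i|$ over all $\beta$ equivalent to $\alpha$.

The classes of loops at $x_i$ form a group $G$. The classes of paths starting at $x_i$ carry the pseudometric $\|\alpha^{-1}\beta\|$. Let $Y$ be the completion of the associated metric space. It is a length space, and $G$ acts on it isometrically by concatenation. If the sequence is precompact, then closed balls in $Y$ are compact.

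**Proposition 8.** Assume that the sequence is precompact and that $\mathrm{Isom}(Y)$ is a Lie group. Then there is $T$ such that $S(M_i,x_i)\le\Lambda_i+T$ for almost all $i$.

## 3. A proof of Proposition 8

We use the usual language of ultraproducts (see [BGT, Appendix A]). An *internal* set or function is an ultraproduct of sets or functions. Induction, finite sums and infima can be used for internal objects, with values in the ultrapowers ${}^*\mathbb N$, ${}^*\mathbb Z$ and ${}^*\mathbb R$. We also use *saturation*: an internal set covered by an increasing sequence of internal sets is contained in one of them. The letters $C,K,R,T,m$ denote ordinary numbers.

**Lemma 9.** For all $R,\delta>0$ there is $T$ with the following property. For every sequence $\alpha$ of paths of length at most $R$, with arbitrary endpoints, $\alpha_i$ is $\approx_T$ to a path of length at most $\|\alpha\|+\delta$ for almost all $i$.

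Moreover, there is an internal function $\nu$ of paths such that $\nu(\alpha)$ depends only on the class of $\alpha$ and is infinitely close to $\|\alpha\|$.

**Proof.** Join $x_i$ to the initial point of $\alpha_i$ by a path $\lambda_i$ of length at most $1$. Apply Definition 7, with $R+1$ and $\delta/5$, to $\lambda$ and $\lambda\alpha$. We get
$$\alpha\approx_{T'}\sigma^{-1}\beta_j^{-1}\beta_k\sigma',$$
where $T'$ depends only on $R$ and $\delta$, and $j,k$ are the same for almost all $i$. Thus $\|\beta_j^{-1}\beta_k\|\le\|\alpha\|+2\delta/5$. There are only $K^2$ sequences $\beta_j^{-1}\beta_k$, so a single bound $T''$ suffices to shorten each of them to within $\delta/5$ of its norm. This proves the first assertion.

Let $\ell_T(\alpha)$ be the infimum of the lengths of the paths that are $\approx_T\alpha$. Let $T_k$ correspond to $R=k$ and $\delta=1/k$. For fixed $k\le m$ and almost all $i$, all paths in $M_i$ of length at most $k$ satisfy
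$$\ell_{T_k}\le\ell_m+2/k.$$
Indeed, a sequence of exceptions would contradict the first assertion. Let $\tau_i$ be the largest $m\le i$ for which this holds in $M_i$ for all $k\le m$. Then $\lim\tau_i=\infty$, and $\nu(\alpha)=(\ell_{\tau_i}(\alpha_i))$ has the required properties. QED.

Let $\Omega_R$ be the ultraproduct of the sets of loops at $x_i$ of length at most $R$. Let $Q$ be a quotient group of $G$. A subset of $Q$ is *bounded* if all its elements are represented in one $\Omega_R$. A set, relation or function on $Q$ is *internal* if its pull-back to every $\Omega_R$ is internal.

Products of bounded internal sets are internal. Each $\Omega_R$ contains an ultraproduct of finite sets that represents the same elements of $Q$ as $\Omega_R$ does. Note that equality in $Q$ need not be internal.

**Definition 10.** A *model* is a quotient $Q$ of $G$, together with a homomorphism $\pi$ from $Q$ onto a dense subgroup of a Lie group $\mathcal L$, such that:

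(i) On each $\Omega_R$, equality in $Q$ is the union of an increasing sequence of internal equivalence relations.

(ii) A subset of $Q$ is bounded if and only if its image is relatively compact.

(iii) If $F\subset U\subset\mathcal L$, with $F$ compact and $U$ open, then some internal set lies between $\pi^{-1}(F)$ and $\pi^{-1}(U)$.

**Lemma 11.** The group $G$, with the closure of its image in $\mathrm{Isom}(Y)$, is a model. In any model, every internal homomorphism from $Q$ to an ultraproduct of groups is trivial, and $\mathcal L$ is connected.

**Proof.** The relations $\approx_T$ give (i). Property (ii) holds because $\mathrm{Isom}(Y)$ acts properly on $Y$.

Finite systems of inequalities $\mathrm{dist}(f\alpha,\beta)<s$ define a base of open sets of isometries $f$. Cover $F$ by finitely many such sets, chosen so that their traces on $\mathcal L$ remain in $U$ when $s$ is replaced by $3s$. The corresponding inequalities $\nu(\beta^{-1}g\alpha)<2s$ define the set required in (iii).

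Let $h$ be an internal homomorphism. For almost all $i$ it gives a map $h_i$ on loops of length at most $10$. This map is constant on $\sim_{10}$-classes, and is multiplicative when the total length is at most $10$. Choose minimizing geodesics $\lambda_z$ from $x_i$ to all points $z$. To a path $\sigma$ from $z$ to $z'$ of length at most $1$, assign $h_i(\lambda_z\sigma\lambda_{z'}^{-1})$.

By subdivision, this assignment extends multiplicatively to all paths. It is invariant under small deformations, hence under all path homotopies. On loops at $x_i$ of length at most $3$ it agrees with $h_i$. As $M_i$ is simply connected, $h$ is trivial on $\Omega_3$. But $\Omega_3$ generates $G$.

Finally, by (ii) and (iii), the homomorphism from $Q$ to the group of components of $\mathcal L$ takes finitely many values on each $\Omega_R$, and has internal level sets there. It is therefore internal as a map to the ultrapower of that group, and so it is trivial. By density, $\mathcal L$ is connected. QED.

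Fix a model in which $\mathcal L$ is not compact. We first define powers $g^N$ for $N\in{}^*\mathbb N$.

Suppose that consecutive terms of an internal sequence in $\Omega_R$ are equal in $Q$. By (i) and saturation, they are related by a single internal equivalence relation. By induction, all the terms are equal in $Q$.

Now suppose that $g_0,\dots,g_N$ is an internal sequence in some $\Omega_R$, with $g_0=1$ and $g_{k+1}=g_kg$ in $Q$. We then put $g^N=g_N$. If $g'_k$ is another such sequence, the preceding observation applied to $g'_kg_k^{-1}$ shows that $g'_N=g_N$. The usual rules for products, inverses and conjugates of powers follow from this uniqueness.

Let $A\ni1$ be a bounded internal set, represented in $\Omega_R$. By saturation, one of the relations in (i) suffices to replace every element of $\Omega_{2R}$ that lies in $A$ by an element of $\Omega_R$. The powers of $g$ can therefore be constructed by internal recursion until they leave $A$. Let $N_A(g)$ be the least $N\ge1$ with $g^N\notin A$, or $\infty$ if there is none. This is an internal function on $Q$.

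Exponential coordinates give a compact neighbourhood $W$ of $1\in\mathcal L$ with the following property. For every neighbourhood $V$ of $1$ there is an integer $m_V$ such that $w,w^2,\dots,w^{m_V}\in W$ implies $w\in V$. Fix a neighbourhood $V_0$ of $1$ and a symmetric internal set $A\supset\pi^{-1}(V_0)$ with $\pi(A^4)\subset W$. Put $e=1/N_A$. This is the *escape norm* of [BGT]. We have $e(g^{-1})=e(g)$, and
$$\pi(g^k)\in V\quad\text{whenever}\quad |k|\,m_V\,e(g)<1. \tag{1}$$
The same holds with $1/N_{A^4}$ in place of $e$. Taking $V=V_0$, or taking $V$ so small that the relevant conjugates of $V$ lie in $V_0$, we obtain
$$e(g)\le C_1/N_{A^4}(g),\qquad e(y^{-1}gy)\le C_B\,e(g)\quad(y\in B) \tag{2}$$
for every bounded set $B$.

**Lemma 12.** There is $C$ such that for all $g,h\in A$,
$$e(gh)\le C\big(e(g)+e(h)\big),\qquad e(g^{-1}h^{-1}gh)\le C\,e(g)\,e(h).$$

**Proof.** We follow Gleason's convolution argument in the form given in [BGT, §8]. Since the elements of $Q$ cannot be counted, we count cosets instead.

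Write $\partial_gf(z)=f(g^{-1}z)-f(z)$, and let $|f|_\infty$ be the supremum of $|f|$. The quantity $|\partial_gf|_\infty$ is subadditive in $g$. Call an internal function $Q\to{}^*[0,1]$ a *bump* if it equals $1$ on $A$ and vanishes outside $A^2$. For two bumps $\psi,\eta$ put
$$H=\{h:\ \psi(yh)=\psi(y)\text{ and }\eta(h^{-1}y)=\eta(y)\text{ for all }y\}.$$
This is a subgroup contained in $A^2$. It is internal, since for $h\in A^2$ it suffices to test $y\in A^4$. Let $n_0\in{}^*\mathbb N$ be the number of cosets $yH$ that meet $A$, and define
$$\varphi(z)=(\psi*\eta)(z)=\frac1{n_0}\sum_{yH}\psi(y)\,\eta(y^{-1}z).$$

By compactness and density, $A^2$ is covered by some number $K$ of left translates of $A$. Hence $0\le\varphi\le K$. Also $\varphi(1)\ge1$, and $\varphi$ vanishes outside $A^4$. If $g^N\notin A^4$, then $1\le|\partial_{g^N}\varphi|_\infty\le N|\partial_g\varphi|_\infty$. So (2) gives
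$$e(g)\le C_1|\partial_g\varphi|_\infty. \tag{3}$$
Left multiplication permutes the cosets, so $\partial_g\varphi$ is given by the same sum with $\partial_g\psi$ in place of $\psi$. For $g\in A$ it follows that
$$|\partial_g\varphi|_\infty\le2K|\partial_g\psi|_\infty,\qquad
|\partial_h\partial_g\varphi|_\infty\le2K|\partial_g\psi|_\infty\sup_{y\in A^3}|\partial_{y^{-1}hy}\eta|_\infty. \tag{4}$$
The constants $C_1$ and $K$ do not depend on the bumps.

Fix a positive $\epsilon\in{}^*\mathbb R$, and put $e'=e+\epsilon$. A *chain* is an internal sequence $z_0,\dots,z_N$ with $z_0\in A$ and $z_k\in A^2$ for $k<N$. Elements of $A^2$ are represented here in a fixed $\Omega_R$. The *cost* of the chain is $\sum e'(z_{k+1}z_k^{-1})$.

Let $D(z)$ be the infimum of the costs of the chains ending at $z$. This function is internal, and equals $1+\epsilon$ outside $A^3$. Let $c\ge\epsilon$ be its infimum outside $A^2$. Then $\psi=\max(0,1-D/c)$ is a bump. Adding one step to a chain shows that
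$$|\partial_g\psi|_\infty\le e'(g)/c. \tag{5}$$

We claim that $c$ is bounded below by a positive real number independent of $\epsilon$. Fix an integer $m\ge8C_1K$. Choose a symmetric internal set $B$ that contains the preimage of a neighbourhood of $1$ and satisfies $B^m\subset A$. Let $\eta$ be the average of the indicator functions of $A,BA,\dots,B^{m-1}A$. It is a bump, and $|\partial_h\eta|_\infty\le1/m$ for $h\in B$. Choose $V$ so that $y^{-1}\pi^{-1}(V)y\subset B$ for all $y\in A^3$.

Given $g\in A$, let $N$ be the least element of ${}^*\mathbb N$ with $N\ge1/(m_Ve'(g))$. By (1), $\pi(g^j)\in V$ for $0\le j<N$. Apply (4) and (5) to the identity
$$\partial_{g^N}\varphi=N\,\partial_g\varphi+\sum_{j=0}^{N-1}\partial_{g^j}\partial_g\varphi,\qquad\varphi=\psi*\eta.$$
We obtain
$$|\partial_g\varphi|_\infty\le\Big(Km_V+\frac{2K}{cm}\Big)e'(g).$$
This also holds for $g\notin A$, where $e(g)=1$.

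Sum this inequality along a chain of cost at most $2c$ that ends outside $A^2$. The product of the steps of the chain lies outside $A$. Hence (3) gives
$$1\le2C_1Km_V\,c+4C_1K/m\le2C_1Km_V\,c+\tfrac12.$$
This proves the claim.

Now take $\varphi=\psi*\psi$. By (2), (4) and (5), for $g,h\in A$ we have
$$|\partial_g\varphi|_\infty\le Ce'(g),\qquad|\partial_h\partial_g\varphi|_\infty\le Ce'(g)e'(h),$$
with $C$ independent of $\epsilon$. Moreover,
$$|\partial_{g^{-1}h^{-1}gh}\varphi|_\infty=|\partial_g\partial_h\varphi-\partial_h\partial_g\varphi|_\infty.$$
By (3), both assertions hold with $e'$ on the right-hand sides. Since $\epsilon$ is an arbitrary positive element of ${}^*\mathbb R$, they hold with $e$. QED.

**Lemma 13.** In every model, $\mathcal L$ is compact.

**Proof.** Suppose not, and choose a model with non-compact $\mathcal L$ of the least dimension. By Lemma 11, $\mathcal L$ is connected, so its dimension is positive. It has no compact normal subgroup of positive dimension: dividing by one, and keeping $Q$, would give a smaller non-compact model.

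By (1), (2) and Lemma 12, the set $H_0=\{e=0\}$ is an internal normal subgroup contained in $\ker\pi$. Equality in $Q_1=Q/H_0$ is therefore internal.

The values of $e$ form an ultraproduct of finite sets, so there is an element $u$ with the least positive value of $e$. This value is infinitesimal, because $\pi(Q)$ contains non-trivial elements arbitrarily close to $1$.

If $\pi(h)$ lies in a small enough neighbourhood of $1$, then $h\in A$ and $Ce(h)<1$. By Lemma 12 and the choice of $u$, the commutator of $u$ and $h$ then lies in $H_0$. Such elements $h$ generate $Q$, since $\mathcal L$ is connected and $\pi(Q)$ is dense. So $u$ is central in $Q_1$. By induction, so are its powers.

Put $N=1/e(u)$. The power $u^k$ is defined whenever $k/N$ is finite. These powers form a central subgroup $Z$ of $Q_1$. By (1), there is a continuous homomorphism $\theta:\mathbb R\to\mathcal L$ such that $\pi(u^k)=\theta(t)$ when $k/N$ is infinitely close to $t$. Its image is central. It is non-trivial, because $u^N\notin A$.

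A one-parameter subgroup either has compact closure or is a proper embedding of $\mathbb R$. The first possibility has been excluded. Hence the powers $u^k\in Z$ that lie in a given bounded set satisfy $|k|\le CN$ for a fixed $C$. In particular, $Z$ is internal.

Now $Q_1/Z\to\mathcal L/\theta(\mathbb R)$ is a model. Property (i) holds because equality is internal. Property (ii) follows by lifting compact sets to $\mathcal L$ and using $\pi(Z)=\theta(\mathbb R)$. For (iii), lift $F$ to a compact set, and surround the lift by a relatively compact open set that projects into $U$. Choose an internal set between their preimages in $Q$. It is bounded, so its image in $Q_1/Z$ is internal.

By minimality, $\mathcal L/\theta(\mathbb R)$ is compact. So $Q_1/Z$ is bounded and has internal equality. It is therefore an ultraproduct of finite groups, and the projection of $Q$ onto it is internal. Lemma 11 gives $Q_1=Z$.

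Finally, distinct powers of $u$ are distinct in $Z$. Otherwise they would be periodic, and $\theta$ would be bounded. Thus $u^k\mapsto k$ defines a non-trivial internal homomorphism $Q\to{}^*\mathbb Z$. This contradicts Lemma 11. QED.

**Proof of Proposition 8.** By Lemmas 11 and 13, $G$ is bounded. Since the diameters are at most $1$, there is $R>0$ such that $\|\alpha\|\le R$ for all classes of paths starting at $x_i$. Apply Lemma 9 to paths of length at most $R+2$, with $\delta=1$. For almost all $i$, every such path from $x_i$ is $\approx_T$ to a path of length at most $R+1$, since otherwise we could choose a sequence of exceptions. Hence $S(M_i,x_i)\le\Lambda_i+T$. QED.

## 4. A proof of Theorem 3

Normalize $d=1$.

**Proposition 14.** For all $p>0$ and $0<\varepsilon<1$ there is $L_1$ with the following property. Let $L\ge L_1$, and let $M$ be closed, simply connected and of diameter $1$. If $x$ and $y$ are joined by at most $L^p$ geodesics of length at most $L$, then $S(M,x)\le L^\varepsilon$.

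**Proof.** Suppose that there is a sequence of counterexamples with $L_i\to\infty$. We omit the index $i$ for now. As in [G2], we look for a scale at which the growth is regular. Put
$$m=\lfloor\tfrac\varepsilon2\log_2L\rfloor,\qquad\Lambda=20\cdot2^m,\qquad T_k=\Lambda-10\cdot2^k\quad(0\le k\le m).$$
Let $c_k$ be the number of $\sim_{T_k}$-classes that contain a loop at $x$ of length at most $2^k$. This sequence is non-decreasing.

Let $\lambda$ be a minimizing geodesic from $x$ to $y$. If $\gamma$ is a loop at $x$ with $|\gamma|\le2^m$, then $\gamma\lambda$ is $\sim_{2^m+2}$ to a geodesic of length at most $2^m+1\le L$. Two loops that give the same geodesic are $\sim_{2^m+3}$. Hence $c_m\le L^p\le2^{Bm}$ for large $L$, where $B=4p/\varepsilon$.

There is an integer $k\in[m/3,2m/3]$ such that
$$c_{k+j}/c_{k-j}\le2^{30Bj}\qquad\text{for }1\le j\le m/3. \tag{6}$$
Otherwise, every such $k$ is the centre of an interval $[k-j,k+j]$ over which $\log_2c$ increases by more than $30Bj$. By Vitali's lemma, there is a disjoint subfamily of these intervals whose triples cover all the centres. The radii in this subfamily sum to less than $m/30$. So the triples contain fewer than $7m/30$ integers, which is impossible for large $m$.

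Put $r=2^k$, and fix $j$ as in (6). Choose loops $g_1,g_2,\dots$ at $x$ of length at most $2^{j-1}r$, for as long as possible, subject to the following condition: $g_a$ is not $\sim_\Lambda$ to $g_b\sigma$ for any $b<a$ and any loop $\sigma$ with $|\sigma|\le2^{1-j}r$.

Let loops $h_s$ of length at most $2^{-j}r$ represent the classes counted by $c_{k-j}$. The products $g_ah_s$ have length at most $2^jr$. Suppose that $g_ah_s\sim_{T_{k+j}}g_bh_t$, with $a\ge b$. Then $g_a\sim_\Lambda g_bh_th_s^{-1}$, so $a=b$. Cancelling $g_a$ gives $h_s\sim_{T_{k-j}}h_t$, so $s=t$. By (6), the selection therefore stops after at most $2^{30Bj}$ steps.

Now divide all lengths in $M_i$ by $r_i$, and let $\Lambda_i$ be the rescaled value of $\Lambda$. The diameters tend to $0$, so every path from $x_i$ can be closed up by a path whose length tends to $0$. Thus the preceding selection shows that the sequence is precompact. It also shows that, for every $j\ge2$, the unit ball of $Y$ is covered by $2^{30Bj}$ closed balls of radius $2^{1-j}$.

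The group $G$ has a dense orbit, so $\mathrm{Isom}(Y)$ is transitive. Hence $Y$ is a homogeneous, locally compact, connected and locally connected metric space of finite dimension. By the theorem of Montgomery and Zippin, in the form used in [G2], the isometry group of such a space is a Lie group.

Proposition 8 now gives, in the original scale,
$$S(M_i,x_i)\le(20+T)\,L_i^{\varepsilon/2}$$
for almost all $i$. This contradicts $S(M_i,x_i)>L_i^\varepsilon$. QED.

**Proof of Theorem 3.** Suppose that there are at most $L^p$ geodesics of length at most $L$. Proposition 14, applied with $\varepsilon/2$, gives $S(M,x)<2L^{\varepsilon/2}$.

By Lemma 6, every homology class of degree at most $L^{1-\varepsilon}$ of the space of paths from $x$ to $y$ is carried by paths of length at most $4(L^{1-\varepsilon}+1)L^{\varepsilon/2}$. This is less than $L$ when $L$ is large. The path space is homotopy equivalent to $\Omega M$. Since $x$ and $y$ are not conjugate, the Morse inequalities complete the proof. QED.

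## 5. A proof of Theorem 2

Normalize $d=1$, so that $\mathrm{Ric}\ge-\kappa$. We verify the hypotheses of Proposition 8 with $\Lambda_i=0$. Classes of paths under $\sim_T$ need not form a Hausdorff manifold, so comparison geometry does not apply to them directly. We therefore introduce a second equivalence relation, which does produce manifolds, and then compare the two.

Choose $r_0\le1$ smaller than the injectivity radius of $M$, and put $\rho=r_0/100$. Let $\Gamma$ be the graph whose vertices are all the points of $M$, and whose edges are the geodesic segments of length in $(0,\rho)$. We call its edge paths *polygons*.

A *lasso* at $x$ is a polygon $\alpha t\alpha^{-1}$, where $\alpha$ starts at $x$ and $t$ is a closed polygon with three edges. Let $N_r(x)\subset\pi_1(\Gamma,x)$ be the subgroup generated by the lassos with $|\alpha|\le r$. It need not be normal. Cutting a homotopy by a fine grid shows that, for polygons starting at $x$,
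$$\alpha\sim_T\beta\quad\Longrightarrow\quad\alpha\beta^{-1}\in N_{T+1}(x). \tag{7}$$

Let $P_r(x)$ be the vertex set of the covering of $\Gamma$ that corresponds to $N_r(x)$, and let $o$ be its base vertex. Measure distances in $P_r(x)$ by the infimum of the lengths of edge paths.

If $\mathrm{dist}(o,v)<r$, then every triangle based at the projection of $v$ lifts to a closed triangle at $v$. By induction on the number of edges, the $\rho$-ball about $v$ projects bijectively onto a $\rho$-ball in $M$. The $\rho/2$-ball projects isometrically. Thus the open ball $B(o,r)$ is a Riemannian manifold locally isometric to $M$. Its concentric closed balls of smaller radius are complete, and hence compact by the Hopf–Rinow argument.

**Lemma 15.** For every $R\ge1$ there is $C=C(n,\kappa,R)$ such that every closed polygon of length at most $R$ that lies in $N_R(x)$ is $\sim_C$ to the constant loop.

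**Proof.** Say that $F$ *works at scale $r$* if, for all $x$, every closed polygon of length at most $r$ in $N_r(x)$ is $\sim_F$ to the constant loop. The number $r_0$ works at scale $r_0$. We show that if $F$ works at scale $r\in[r_0,R]$, then $F+C'r$ works at scale $2r$, where $C'=C'(n,\kappa,R)$. The lemma follows by summing a geometric series.

*Step 1: a bounded list of paths.* Put $\delta=r/10$. By the Bishop–Gromov inequality, the closed $2\delta$-ball about $o\in P_r(x)$ is covered by $K_0=K_0(n,\kappa,R)$ closed $\delta$-balls centred in it. Let $\beta_j$ be the projections of minimizing geodesics from $o$ to the centres.

For every polygon $\alpha$ from $x$ with $|\alpha|\le2\delta$, there are $j$ and $\sigma$ with $|\sigma|\le\delta$ and $\alpha\sigma^{-1}\beta_j^{-1}\in N_r(x)$. This loop has length at most $5\delta$. Therefore
$$\alpha\sim_{F+3\delta}\beta_j\sigma,\qquad|\beta_j|\le2\delta,\quad|\sigma|\le\delta. \tag{8}$$
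This holds at every starting point, and it extends from polygons to arbitrary paths.

Cut a path $\alpha$ from $x$ of length at most $5r$ into $50$ pieces of length at most $\delta$. Apply (8) repeatedly, each time to the leftover path $\sigma$ followed by the next piece. We obtain
$$\alpha\sim_{F+16r}\beta\sigma,\qquad|\sigma|\le\delta, \tag{9}$$
where $\beta$ belongs to a list of at most $K=K_0^{50}$ paths depending only on $x$.

*Step 2: a good length bound.* Let $J(T)$ be the set of paths in the list that are $\sim_T$ to a path of length at most $3r+\delta$. This set increases with $T$. So there is $T$ with
$$F+17r\le T\le F+(17+10K)r,\qquad J(T-r)=J(T+9r).$$
This $T$ has the following property.

$(*)$ *If a path $\alpha$ from $x$ of length at most $5r$ is $\sim_{T+8r}$ to a path of length at most $3r$, then it is $\sim_T$ to a path of length at most $4r$.*

Indeed, the path $\beta$ in (9) then belongs to $J(T+9r)$, and hence to $J(T-r)$.

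*Step 3: the contraction.* Let $\gamma\in N_{2r}(x)$ have length at most $2r$. Choose a product of lassos with tails of length at most $2r$ that has the same reduced form as $\gamma$. Write this product edge by edge as $e_1\cdots e_N$, and let $w_k$ be the reduced form of $e_1\cdots e_k$.

Join $x$ to the $k$-th vertex by a path $t_k$ inside the lasso containing that vertex. For a vertex on the tail, use the initial part of the tail. For the other two vertices, use the tail followed by one or two edges of the triangle. Then $t_0$ and $t_N$ are constant, $|t_k|\le3r$, and $t_{k-1}e_k\sim_{3r}t_k$.

The polygons $w_k$ may be very long. We replace them by short paths, making one choice for each reduced polygon. Define a partial function $f$ on reduced polygons starting at $x$, by recursion on the number of edges:

- If $|w|\le2r$, put $f(w)=w$.
- Otherwise write $w=w'e$. If $f(w')$ is defined and $f(w')e$ is $\sim_T$ to a path of length at most $4r$, let $f(w)$ be one such path.

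The domain of $f$ is closed under taking initial segments. Whenever $f(w'e)$ is defined, we have $f(w'e)\sim_Tf(w')e$.

We claim that $f(w_k)$ is defined for every $k$, and that the loop $f(w_k)t_k^{-1}$ is $\sim_{T+4r}$ to the constant loop. This is clear for $k=0$. Assume it for $k-1$.

If $e_k$ cancels the last edge of $w_{k-1}$, then $w_k$ is an initial segment of $w_{k-1}$, so $f(w_k)$ is defined. Otherwise $w_k=w_{k-1}e_k$. The induction hypothesis gives $f(w_{k-1})e_k\sim_{T+8r}t_k$, so $f(w_k)$ is defined by $(*)$.

In both cases $f(w_k)\sim_{T+r}f(w_{k-1})e_k$. Consequently,
$$f(w_k)t_k^{-1}\ \sim_{T+4r}\ f(w_{k-1})e_kt_k^{-1}\ \sim_{8r}\ f(w_{k-1})t_{k-1}^{-1}.$$
This proves the claim.

Since $|w_N|\le|\gamma|\le2r$, we have $f(w_N)=w_N$. So $\gamma$ is $\sim_{T+4r}$ to the constant loop, and $F+(21+10K)r$ works at scale $2r$. QED.

**Lemma 16.** Let $(M_i^n,x_i)$ be closed simply connected manifolds of diameter $1$ with $\mathrm{Ric}\ge-\kappa$, and let $\Lambda_i=0$. Then the sequence is precompact, and $\mathrm{Isom}(Y)$ is a Lie group.

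**Proof.** Choose the numbers $r_0$ for $M_i$ so that they tend to $0$. Given $\delta$, Lemma 15 provides a number $F$, independent of $i$, that works at scale $10\delta$. Iterating (8) as in Step 1 proves precompactness.

Next we approximate $Y$ by manifolds. Fix $R,\delta>0$, and let $T\ge4R$ be large. Let $\alpha,\beta$ be sequences of polygons from $x_i$ of length at most $R$. Let $\hat\alpha_i,\hat\beta_i$ be the endpoints of their lifts to $P_T(x_i)$. Then
$$\|\alpha^{-1}\beta\|\le\lim\mathrm{dist}(\hat\alpha_i,\hat\beta_i)\le\|\alpha^{-1}\beta\|+\delta.$$
For the first inequality, let $\sigma_i$ be the projection of a minimizing geodesic from $\hat\alpha_i$ to $\hat\beta_i$, and apply Lemma 15 to $\alpha_i\sigma_i\beta_i^{-1}$. The second follows from Lemma 9 and (7), once $T$ is large in terms of $R$ and $\delta$.

The $R$-balls in $P_T(x_i)$ are uniformly totally bounded, so their ultralimit is the Gromov–Hausdorff limit of a subsequence. Let $R\to\infty$ and $\delta\to0$. We see that $Y$ is the pointed Gromov–Hausdorff limit of $n$-manifolds $(U_j,g,o_j)$ with $\mathrm{Ric}\ge-\kappa$, in which the closed $j$-ball about $o_j$ is compact.

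These manifolds need not be complete. We replace them by complete ones, using a warped product form of the time change studied in [St].

By [CC, Theorem 6.33], for large $j$ and each $z\in B(o_j,j/2)$ there is a smooth cut-off function that equals $1$ on $B(z,1)$ and is supported in $B(z,2)$. Its gradient and Laplacian are bounded in terms of $n$ and $\kappa$. Sum these functions over a maximal $1$-separated subset of $B(o_j,j/2)$. The supports have bounded overlap, by the Bishop–Gromov inequality. Composing the sum with a fixed smooth function, we get a compactly supported function $0\le\phi\le1$ such that
$$\phi=1\text{ on }B(o_j,j/2),\qquad|\nabla\phi|+|\Delta\phi|\le C(n,\kappa).$$

Let $U'_j$ be the component of $\{\phi>0\}$ containing $o_j$. On $U'_j\times S^1$ consider the metric
$$\phi^{-2}g+j^{-2}\phi^{2(n-2)}dt^2.$$
It is complete, because $\log\phi$ is proper and is Lipschitz for this metric.

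Put $v=|\nabla\phi|^2-\phi\Delta\phi$. In the standard formulas for a conformal change and for a warped product, the terms containing the Hessian of $\phi$ cancel. On vectors tangent to $U'_j$, the new Ricci tensor equals
$$\mathrm{Ric}_g-v\,\phi^{-2}g-(n-1)(n-2)\,\phi^{-2}d\phi\otimes d\phi.$$
On the unit vector tangent to the circle it equals $(n-2)v$, and the mixed terms vanish.

These complete $(n+1)$-manifolds thus have a uniform lower Ricci bound. Over $B(o_j,j/2)$ they are products with a circle of length $2\pi/j$, so they also converge to $Y$. By a theorem of T. Colding and A. Naber [CN], the isometry group of a pointed limit of complete manifolds of fixed dimension with a uniform lower Ricci bound is a Lie group. QED.

**Proof of Theorem 2.** If $M$ is not simply connected, a shortest non-contractible closed curve is a closed geodesic of length at most $2d$. So let $M$ be simply connected, with $d=1$.

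There is $S=S(n,\kappa)$ such that $S(M,x)<S$ for all such $M$ and all $x$. Otherwise a sequence with $S(M_i,x_i)\ge i$ would contradict Lemma 16 and Proposition 8.

Lemma 6 now gives (c). To obtain (b), apply that lemma with $m=1$ to any contraction of the given loop. The tracks of the two ends of the family, together with the shortened family, form a contraction through loops of length at most $l+4S$.

For (a), let $q\le n$ be the least integer with $\pi_q(M)\ne0$. By Lemma 6, a non-trivial element of $\pi_{q-1}(\Omega M)=\pi_q(M)$ is represented by loops of length at most $2qS$. The Lyusternik–Fet minimax argument, applied to this family, gives a non-trivial closed geodesic of length at most $2nS$. QED.
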